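\documentclass{article}

\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}

\title{Exact Realization of Chern Numbers by Manifolds\\ with Ample Cotangent Bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
If a complex projective manifold of dimension $n\geq2$ has ample cotangent bundle, then the ratio of its Chern numbers $K^n$ and $K^{n-2}c_2$ lies in $(1,2+2/n]$. We prove a converse. Every sufficiently large pair of integers whose ratio keeps a fixed distance from the ends of this interval is attained exactly, provided that it satisfies explicit congruences, which are necessary. For surfaces, the fundamental group can also be any prescribed projective group. This solves the density problem for Chern slopes of surfaces with ample cotangent bundle, and proves a conjecture of Troncoso and Urz\'ua on hyperbolic surfaces. In every dimension, we also prescribe all Chern numbers at once throughout an open cone. The manifolds are complete intersections whose Chern numbers are corrected by many local modifications of the ambient space.
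\end{abstract}

\section{Introduction}

Which integers can be the Chern numbers of a complex projective manifold whose cotangent bundle is ample? Questions of this kind belong to the geography of varieties, and they come in an approximate and an exact form. The approximate form concerns ratios of Chern numbers and their limits (see~\cite{Som84,Hun89,RU15,TU23}). The exact form prescribes the numbers themselves, and has been studied mainly for surfaces of general type (see~\cite{Per81,Che87,Che91}).

Here we treat the exact form for ample cotangent bundles, in every dimension. We first consider the two Chern numbers that appear in the Miyaoka--Yau inequality. Once they are large and their ratio is away from its extreme values, the known inequalities and some explicit congruences turn out to be the only obstructions.

For a projective manifold $S$ of dimension $n\geq2$, put
\[
a(S)=K_S^n,\qquad b(S)=K_S^{n-2}c_2(S),
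\]
and call $a(S)/b(S)$ the slope of $S$. If $\Omega_S$ is ample, the inequalities of Fulton--Lazarsfeld~\cite{FL83} and Yau~\cite{Yau77} give
\begin{equation}\label{eq:range}
0<b(S)<a(S)\leq\Bigl(2+\frac2n\Bigr)b(S).
\end{equation}
The last inequality is an equality precisely for quotients of the complex ball.

\begin{theorem}[Exact realization]\label{thm:main}
Let $n\geq2$ and $\delta>0$. There is a number $N_{\delta,n}$ such that, for all integers $a,b$ with
\[
b>N_{\delta,n},\qquad 1+\delta\leq\frac ab\leq2+\frac2n-\delta,
\]
the following are equivalent:
\begin{itemize}
\item Some projective manifold $S$ of dimension $n$ with ample cotangent bundle has $a(S)=a$ and $b(S)=b$.
\item The pair $(a,b)$ satisfies
\begin{equation}\label{eq:congruences}
\begin{cases}
24\mid 2b+na,&\text{if $n$ is even},\\
2\mid a\quad\text{and}\quad 48\mid 2b+(n-3)a,&\text{if $n$ is odd}.
\end{cases}
\end{equation}
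\end{itemize}
\end{theorem}

The congruences are topological. For surfaces they reduce to Noether's condition $12\mid c_1^2+c_2$. For threefolds they say that $K^3$ is even and $\chi(K)=b/24$ is an integer, and the range~\eqref{eq:range} reads $24\chi(K)<K^3\leq64\chi(K)$. Together with the ball quotients, the theorem shows that the set of slopes in dimension $n$ is exactly $\mathbb Q\cap(1,2+2/n]$.

A projective group is the fundamental group of a projective manifold. For surfaces, this group can be fixed without losing any of the range.

\begin{theorem}[Prescribed fundamental group]\label{thm:group}
Let $G$ be a projective group. If $n=2$, then Theorem~\ref{thm:main} holds with the additional requirement $\pi_1(S)\cong G$, for a threshold that also depends on $G$. If $n\geq3$, the same is true in the range $1+\delta\leq a/b\leq2-\delta$.
\end{theorem}

We compare the surface case with the existing density results. Conduch\'e and Palmieri~\cite{CP06} studied whether the slopes of surfaces with ample cotangent bundle are dense in $(1,3]$, and proved density in $(1,2)$. With no condition on the cotangent bundle, Roulleau and Urz\'ua~\cite{RU15} proved density in $[1,3]$ for simply connected minimal surfaces of general type. Troncoso and Urz\'ua~\cite{TU23} extended this to every projective group. They conjectured that density persists for surfaces with ample canonical class. They also conjectured that it persists for Brody hyperbolic surfaces, whenever $G$ is the fundamental group of one such surface. Falla Luza~\cite{Fal26} recently obtained further density results with prescribed group, including examples with ample canonical class.

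A manifold with ample cotangent bundle is hyperbolic and has ample canonical class~\cite[\S6.3]{Laz04}. Thus Theorem~\ref{thm:group} proves both conjectures, for every projective group. It also shows that the slopes of simply connected surfaces with ample cotangent bundle form the set $\mathbb Q\cap(1,3)$.

Our construction controls all Chern numbers simultaneously. Let $\Lambda$ be the complex cobordism group in real dimension $2n$, viewed as a lattice in the space $\Lambda_\RR$ of real vectors of Chern numbers. Call an open cone $O\subset\Lambda_\RR$ \emph{filled} if, for every compact $\mathcal K\subset O$ and all sufficiently large real $\lambda$, each class in $\Lambda\cap\lambda\mathcal K$ contains a connected projective manifold with ample cotangent bundle. Call it \emph{$G$-filled} if these manifolds can be chosen with fundamental group $G$.

\begin{theorem}[All Chern numbers]\label{thm:all}
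Let $n\geq2$. For every projective group $G$ there is a nonempty $G$-filled cone. There is also a filled cone whose closure contains the class of every $n$-dimensional projective manifold with globally generated cotangent bundle.
\end{theorem}

In particular, a positive proportion of all complex cobordism classes contain a simply connected manifold with ample cotangent bundle. For $n\geq3$, we know of no earlier result of this kind even for ample canonical class. We do not determine the largest filled cone when $n\geq3$, and we do not estimate the thresholds.

The plan of the proof comes from Schein's exact realization of subgraph counts~\cite{Sch26}. One first replaces an approximate solution by one that leaves room for modifications in every direction. One then completes the prescribed coordinates to a nearby lattice point, and removes the error by modifications with disjoint supports, whose effects add. In our setting, a general complete intersection takes the place of the random graph, and the modifications are toric blow-ups of the ambient space over distinct points.

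Several geometric ideas are also borrowed. Persson~\cite{Per81} adjusted the invariants of double covers by imposing singularities, and Solomadin and Ustinovskiy~\cite{SU16} used toric blow-ups to produce generators of the cobordism ring. Complete intersections in a product, with a small polarization on one factor, were used in~\cite{TU23}, following Catanese~\cite{Cat00}. Our proof of ampleness is an adaptation of Brotbek's~\cite{Bro16}. Further credits accompany the individual lemmas. What we add is a finite list of modifications that generate all of $\Lambda$ and can be applied in large numbers while the cotangent bundle stays ample.

Section~\ref{sec:prelim} collects the standard tools, and Section~\ref{sec:robust} supplies the approximate solutions. The ampleness criterion is in Section~\ref{sec:ample}. We construct the modifications in Section~\ref{sec:local}, combine them in Section~\ref{sec:corrections}, and deduce the three theorems in Section~\ref{sec:proof}.

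\section{Preliminaries}\label{sec:prelim}

\subsection{Manifolds and line bundles}

Fix $n\geq2$. Projective manifolds are complex and connected. We usually write line bundles additively, identify them with their first Chern classes, and omit pullbacks from the notation. The symbol $\equiv$ denotes numerical equivalence.

A line bundle $L$ \emph{generates $1$-jets} if its global sections surject onto $L/\mathfrak m_x^2L$ at every point $x$. Equivalently, it is globally generated and defines an unramified morphism to projective space. Such a morphism is finite, so $L$ is ample. The property survives restriction to a submanifold and addition of a globally generated line bundle.

We use two topological results. By the Lefschetz theorem, a smooth ample divisor in a projective manifold of dimension at least three is connected and has the same fundamental group as the manifold. The second result is the connectivity theorem~\cite[\S2]{FL81}. It states that if $S$ is a projective manifold and $f:S\to\PP^N$ has image of dimension at least two, then the preimage of every hyperplane is connected, and its fundamental group surjects onto $\pi_1(S)$.

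\subsection{Cobordism classes}

The Chern numbers embed $\Lambda$ as a full lattice in $\Lambda_\RR$, on which we fix a norm. We regard $a$ and $b$ as linear forms on $\Lambda_\RR$, with $K=-c_1$.

Let $P$ be a projective manifold of dimension $n+d$, and let $L_1,\dots,L_d$ be arbitrary line bundles on it. The zero set of a transversal $C^\infty$ section of $\bigoplus L_j$ is stably complex. Its class $[P;L_1,\dots,L_d]\in\Lambda$ is called a \emph{virtual complete intersection}. Its Chern number for a monomial $\psi$ of degree $n$ is
\begin{equation}\label{eq:virtual}
\int_P\psi\Bigl(\frac{c(P)}{\prod_j(1+L_j)}\Bigr)L_1\cdots L_d.
\end{equation}
The same construction applies to any closed stably complex manifold in place of $P$.

By a theorem of Milnor, the complex cobordism ring is generated by projective spaces and smooth hypersurfaces of bidegree $(1,1)$ in products of two projective spaces (see~\cite[Chapter~VII]{Sto68}). Hence $\Lambda$ is spanned by complete intersections in products $\Pi$ of projective spaces with $\dim\Pi\leq2n$.

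The following observation will allow us to ignore positivity when computing a span.

\begin{lemma}[Polynomial spans]\label{lem:span}
Let $f$ be a map from $\ZZ^m$ to a lattice, given by polynomials with rational coefficients. If $U\subset\ZZ^m$ contains arbitrarily large cubes, then $f(U)$ and $f(\ZZ^m)$ generate the same subgroup.
\end{lemma}

\begin{proof}
If $e>\deg f$, the $e$-th finite difference of $f$ in each coordinate vanishes. This relation among $e+1$ consecutive values has integer coefficients, the first and last of which are $\pm1$. Applying it one coordinate at a time expresses every value of $f$ as an integer combination of its values on a cube of side $e$.
\end{proof}

\section{Choosing a robust base}\label{sec:robust}

Our manifolds will map onto an auxiliary manifold $X$, with branching measured by a polarization $H$. The modifications use up a bounded multiple of $H$. To retain the slope of $X$, we therefore need $H$ to be small compared with the Chern classes of $X$.

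\begin{definition}\label{def:robust}
A \emph{base} is an $n$-dimensional projective manifold $X$ with a line bundle $H$ that generates $1$-jets and defines a morphism birational onto its image. A vector $v\in\Lambda_\RR$ is \emph{robust} if there are bases $(X_i,H_i)$ and numbers $\lambda_i>0$ such that
\[
\lambda_i^{-1}[X_i]\to v,\qquad \lambda_i^{-1}\int_{X_i}H_i^j\,\psi(c(X_i))\to0
\]
for all $1\leq j\leq n$ and all monomials $\psi$ of degree $n-j$.
\end{definition}

The first supply of robust vectors comes from Pardini's covering trick~\cite{Par05}. The fact about ball quotients in the next proof is known (see~\cite{Eys18,LP24}), and we recall its short proof.

\begin{lemma}[Abelian covers]\label{lem:covers}
The class of an $n$-dimensional projective manifold with globally generated cotangent bundle is robust. In particular, there is a robust vector with $b>0$ and slope $2+2/n$.
\end{lemma}

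\begin{proof}
If $\Omega_X$ is globally generated, the Albanese map $\alpha:X\to\mathcal A$ is finite and unramified. The map from $X$ to the normalization of $\alpha(X)$ is unramified and dominant with normal target, so it is \'etale. Replacing $X$ by this normalization divides its class by a positive integer. We may thus assume that $\alpha$ is unramified and birational onto its image.

Let $X_i$ be a component of the pullback of $X$ under multiplication by $i$ on $\mathcal A$, and let $\lambda_i$ be the degree of the \'etale map $X_i\to X$. The other projection $\alpha_i:X_i\to\mathcal A$ is unramified and birational onto its image. Fix a very ample line bundle $\Theta$ on $\mathcal A$ and put $H_i=\alpha_i^*\Theta$. Then $(X_i,H_i)$ is a base, $[X_i]=\lambda_i[X]$, and $i^2H_i\equiv\alpha^*\Theta$. The integrals in Definition~\ref{def:robust} are therefore $O(\lambda_i i^{-2j})$.

For the second assertion, we use Kazhdan's theorem~\cite{Kaz77} that some torsion-free cocompact arithmetic lattice $\Delta\subset PU(n,1)$ preserves a nonzero holomorphic $1$-form $\beta$ on the ball. The commensurator of $\Delta$ is dense in $PU(n,1)$, which acts transitively on tangent lines. Hence the translates of $\beta$ by the commensurator span every cotangent space. Finitely many of them span over a compact set whose $\Delta$-translates cover the ball. Each is invariant under a finite-index subgroup of $\Delta$. Their $\Delta$-translates thus form a finite set that spans everywhere and is fixed by a finite-index subgroup. The corresponding ball quotient has globally generated cotangent bundle and slope $2+2/n$.
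\end{proof}

To prescribe the fundamental group, we need simply connected bases. We will check simple connectivity with the following criterion.

\begin{lemma}[Cyclic covers]\label{lem:cyclic}
Let $\sigma$ be an automorphism of finite order of a projective surface $S$, with nonempty fixed set $R$, such that $\langle\sigma\rangle$ acts freely on $S\setminus R$. Let $J$ be a union of disjoint $\sigma$-invariant smooth rational curves. Suppose that $R\cup J$ is connected and that $\pi_1(R\cup J)\to\pi_1(S)$ is onto. If $S/\sigma$ is simply connected, then so is $S$.
\end{lemma}

\begin{proof}
Let $\widetilde R,\widetilde J$ be the preimages of $R,J$ in the universal cover $\widetilde S$. Their union is connected. Choose a lift $\widetilde\sigma$ fixing a point of $\widetilde R$; it has the same order as $\sigma$. By uniqueness of lifts, its fixed set $\Psi$ is open and closed in $\widetilde R$.

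Each component of $\widetilde J$ maps isomorphically onto a component of $J$. If it meets $\Psi$, it is preserved by $\widetilde\sigma$, and so all of its points in $\widetilde R$ belong to $\Psi$. The union of $\Psi$ and the components meeting it is therefore open and closed in $\widetilde R\cup\widetilde J$. Hence $\Psi=\widetilde R$.

For a deck transformation $g$, the map $g\widetilde\sigma g^{-1}$ is a lift of $\sigma$ fixing $\widetilde R$, so it equals $\widetilde\sigma$. Thus $\pi_1(S)$ acts properly discontinuously on $\widetilde S/\widetilde\sigma$. If $gx=\widetilde\sigma^jx$, then either $\sigma^j=1$ or $x\in\widetilde R$, and in both cases $gx=x$. The action is therefore free. So $\widetilde S/\widetilde\sigma\to S/\sigma$ is a connected covering with group $\pi_1(S)$, which must be trivial.
\end{proof}

The surfaces below use Hirzebruch's arrangement of elliptic curves~\cite{Hir84}. The idea of passing to a simply connected quotient and adding a few branch curves is due to Roulleau and Urz\'ua~\cite{RU15}. We use two successive covers in order to obtain a small very ample divisor.

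\begin{lemma}[Simply connected bases]\label{lem:simply}
For every $n$, a sequence of simply connected bases gives a robust vector with $b>0$ and slope $2$. For $n=2$, such a sequence also exists with slope $3$.
\end{lemma}

\begin{proof}
For slope $2$, take a smooth intersection of $i$ quadrics in $\PP^{n+i}$ with its hyperplane class. It has $H^n=2^i$ and $c_j=\bigl((-i)^j/j!+O(i^{j-1})\bigr)H^j$, so we may take $\lambda_i=2^ii^n$. From now on, let $n=2$.

\smallskip\noindent\emph{The arrangement.}
Put $\omega=e^{\pi\mathrm i/3}$ and $T=\mathbb C/\ZZ[\omega]$, and consider the maps $T^2\to T$ given by
\[
\ell_1=z,\qquad \ell_2=z',\qquad \ell_3=z-z',\qquad \ell_4=z-\omega z'.
\]
Their pairwise determinants are units, so any two of them define an automorphism of $T^2$. None of them vanishes at the $2$-torsion point $\tau=(\omega^2/2,1/2)$. Let $Y$ be the Kummer surface of $T^2$, which is a simply connected K3 surface. The $\ell_i$ induce elliptic pencils $f_i:Y\to\PP^1$, whose fibre classes satisfy $F_i^2=0$ and $F_iF_j=2$ for $i\neq j$.

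Let $e$ be a positive even integer and put $m=e^2/2$. The curve $\{x:\ell_i(ex)=\ell_i(\tau)\}$ consists of $e^2$ fibres of $\ell_i$, is invariant under $-1$, and contains no $2$-torsion point. Its image $C_i\subset Y$ is a union of $m$ smooth fibres of $f_i$. Any two of the $C_i$ meet transversally, and their intersection is the image $\Sigma$ of $\{x:ex=\tau\}$. This set has $2m^2$ points.

Choose general fibres $\Phi_3,\Phi_4$ of $f_3,f_4$. Let $X_0$ be the blow-up of $Y$ at the $2(m+1)^2$ points of $(C_3\cup\Phi_3)\cap(C_4\cup\Phi_4)$. Write $\mathcal E'$ for its exceptional divisor and $\mathcal E$ for the part over $\Sigma$. The strict transforms $D_1,\dots,D_4$ of $C_1$, $C_2$, $C_3\cup\Phi_3$, $C_4\cup\Phi_4$ satisfy
\[
D_i\sim mF_i-\mathcal E\quad(i=1,2),\qquad D_i\sim(m+1)F_i-\mathcal E'\quad(i=3,4).
\]
The curves $D_1+D_2$ and $D_3+D_4$ are smooth and meet transversally in $8m$ points. Also, $\mathcal E'-\mathcal E$ is disjoint from $D_1+D_2$.

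\smallskip\noindent\emph{The covers and the polarization.}
Represent each $F_i$ by a general fibre, and take rational functions on $X_0$ with
\[
\operatorname{div}g_1=D_1-D_2-m(F_1-F_2),\qquad
\operatorname{div}g_2=D_3-D_4-(m+1)(F_3-F_4).
\]
Let $X\to X_1\to X_0$ be the normal cyclic covers obtained by adjoining first $t_1=g_1^{1/m}$ and then $t_2=g_2^{1/(m+1)}$. They do not depend on the chosen fibres. As these fibres vary, the open sets $U=Y\setminus\bigcup F_i$ cover $Y$. Over $U$, both $g_i$ are morphisms to $\PP^1$, and the equations $t_1^m=g_1$, $t_2^{m+1}=g_2$ define a smooth surface in $X_0\times\PP^1\times\PP^1$. This surface is $X$. Likewise, $X_1$ is smooth. The two covers are totally ramified over $D_1+D_2$ and $D_3+D_4$, respectively, and are \'etale elsewhere.

Let $R_i\subset X$ be the reduced preimage of $D_i$. The functions $t_1,t_2$ give linear equivalences
\[
M_1=R_1+F_2\sim R_2+F_1,\qquad M_2=R_3+F_4\sim R_4+F_3.
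\]
Each of these pencils has no base point over $U$, so $M_1$ and $M_2$ are globally generated. Over $U$, the function $g_2$ is a ratio of generators of the ideal that was blown up, so it embeds $X_0$ in $U\times\PP^1$. Consequently $(t_1,t_2)$ embeds the part of $X$ over $U$ in $U\times\PP^1\times\PP^1$. If $H_0$ is a fixed very ample divisor on $Y$, it follows that $H=H_0+M_1+M_2$ is very ample.

\smallskip\noindent\emph{The invariants.}
The map $X\to X_0$ has degree $m(m+1)$. The ramification formula and the definition of $H$ give
\begin{align*}
K_X&\equiv(m-1)(F_1+F_2)+m(F_3+F_4)-\Bigl(2-\frac2m\Bigr)\mathcal E-\Bigl(1-\frac2{m+1}\Bigr)\mathcal E',\\
H&\equiv H_0+\sum_iF_i-\frac1m\mathcal E-\frac1{m+1}\mathcal E'.
\end{align*}
On $X_0$ we have $(\sum F_i)^2=24$, while $\mathcal E^2$, $\mathcal E\mathcal E'$ and $\mathcal E'^2$ are all $-2m^2+O(m)$. Hence
\[
K_X^2=6m^4+O(m^3),\qquad HK_X=O(m^3),\qquad H^2=O(m^2).
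\]
The Euler characteristics of $X_0$ and $\bigcup D_i$ are $24+2(m+1)^2$ and $-8m$, and that of $\bigcup R_i$ is $O(m^2)$. Thus $c_2(X)=2m^4+O(m^3)$. Dividing by $m^4$ and letting $e\to\infty$ gives a robust vector of slope $3$.

\smallskip\noindent\emph{The fundamental group.}
Apply Lemma~\ref{lem:cyclic} to $X_1\to X_0$, with $J$ the preimage of $\mathcal E$. Each component of $J$ is a cyclic cover of $\PP^1$ totally ramified at exactly two points, so it is an invariant smooth rational curve. The set $R\cup J$ is the preimage of $C_1\cup C_2$. It is therefore the preimage of a very ample divisor under the surjection $(f_1,f_2):X_1\to\PP^1\times\PP^1$. The connectivity theorem applies, and $X_1$ is simply connected.

For $X\to X_1$, let $J$ be the preimage of $\mathcal E'-\mathcal E$. Each of these exceptional curves splits into $m$ copies in $X_1$, and each copy meets the branch curve transversally in two points. So $J$ again consists of disjoint invariant smooth rational curves. The preimage of $\Phi_3\cup\Phi_4$ contains $J$ and lies in $R_3\cup R_4\cup J$. By the connectivity theorem, it is connected and its fundamental group surjects onto $\pi_1(X)$. It meets every component of $R_3\cup R_4$, since $F_3F_4>0$. Lemma~\ref{lem:cyclic} now shows that $X$ is simply connected.
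\end{proof}

Theorem~\ref{thm:main} prescribes two Chern numbers, whereas our corrections aim at a whole cobordism class. The next lemma identifies the pairs that extend to a class, and finds an extension near any given real one.

\begin{lemma}[Arithmetic completion]\label{lem:arithmetic}
The image of $(a,b):\Lambda\to\ZZ^2$ is the lattice defined by~\eqref{eq:congruences}. There is a constant $C_n$ such that, whenever $v\in\Lambda_\RR$ maps to this lattice, some $v'\in\Lambda$ has the same image and satisfies $\lVert v-v'\rVert\leq C_n$.
\end{lemma}

\begin{proof}
Take a stably complex manifold with numbers $a,b$. The virtual intersection $M$ of $n-2$ copies of its canonical class has real dimension four and satisfies
\[
c_1^2(M)=(n-1)^2a,\qquad p_1(M)=(3-n)a-2b.
\]
Its Todd genus $(3c_1^2-p_1)/24$ is an integer, so $24\mid 3n(n-2)a+na+2b$. For even $n$ this is~\eqref{eq:congruences}. For odd $n$, the class $c_1(M)=-(n-1)K$ is even. Then $M$ is spin, and Rokhlin's theorem gives $48\mid p_1(M)$. Moreover, the virtual intersection of $n-1$ copies of $K$ has first Chern number $-na$, which must be even.

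Conversely, let $e=n+3+2i$ with $i\geq0$. In $\PP^{n+1+i}$, take the virtual intersection of $\OO(e)$ and $i$ copies of $\OO(-1)$. Its canonical class is the hyperplane class, and~\eqref{eq:virtual} gives
\[
(a,b)=(-1)^i\Bigl(e,\ \frac{e(e^2-n-1)}2\Bigr).
\]
By Lemma~\ref{lem:span}, the image contains $(e,e(e^2-n-1)/2)$ for every integer $e$ of the same parity as $n+1$. For even $n$, the values $e=1,3$ show that it contains $(1,-n/2)$ and $(0,12)$. For odd $n$, the values $e=2,4$ show that it contains $(2,3-n)$ and $(0,24)$. In each case these two vectors generate the lattice~\eqref{eq:congruences}.

Finally, the kernel of $(a,b)$ on $\Lambda$ is a full lattice in its kernel on $\Lambda_\RR$. We take $C_n$ to be its covering radius.
\end{proof}

\section{Making the cotangent bundle ample}\label{sec:ample}

For the rest of the paper, put
\[
d=3n+1,\qquad r=16n+1,\qquad k=r+1.
\]
We need an ampleness criterion whose constants do not depend on the ambient space, and which lets the classes of the equations vary independently. We use the perturbed Fermat equations of Brotbek~\cite{Bro16}. Results with the optimal number of equations are proved in~\cite{BD18,Xie18}, and almost proportional line bundles are treated in~\cite{Xie16}. With $3n$ equations the proof is short.

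\begin{lemma}[Ample intersections]\label{lem:ample}
Let $Q$ be a projective manifold of dimension $4n$. Let $A,B_1,\dots,B_{3n}$ be line bundles that generate $1$-jets, with each $2A-B_j$ nef. Then there are divisors $D_j\in|rA+B_j|$ such that each $D_1\cap\dots\cap D_j$ is smooth of codimension $j$, and $S=D_1\cap\dots\cap D_{3n}$ has ample cotangent bundle.
\end{lemma}

\begin{proof}
Choose sections $\zeta_0,\dots,\zeta_{4n}$ of $A$ with no common zero. Define $D_j$ by
\[
\sum_{i=0}^{4n}g_{ij}\zeta_i^r=0,
\]
where the $g_{ij}\in H^0(Q,B_j)$ are general. These linear systems have no base points, so Bertini's theorem gives the smoothness assertions.

\smallskip\noindent\emph{A rank condition.}
Let $\PP_Q$ be the bundle of tangent lines of $Q$, which has dimension $8n-1$, and let $\OO(1)$ be the dual of its tautological line bundle. For a line bundle $L$ on $Q$, the $1$-jets of sections along tangent lines form a bundle $J(L)$ of rank two on $\PP_Q$. It is an extension of $L$ by $L\otimes\OO(1)$. Put $\mathcal J=\bigoplus_jJ(rA+B_j)$, a bundle of rank $6n$.

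Fix a tangent line at a point where exactly $\ell\geq1$ of the $\zeta_i$ are nonzero. For each such $i$, the jets of the sections $g_{ij}\zeta_i^r$ form a vector in the fibre of $\mathcal J$. These vectors are the columns of a $6n\times\ell$ matrix. The matrix depends linearly on the $g_{ij}$, and every matrix occurs, because each $B_j$ generates $1$-jets. The other terms of the equations have zero jets. Thus the line belongs to $\PP_S$ exactly when the columns sum to zero.

For $\ell\geq2$, the matrices with column sum zero and rank less than $\ell-1$ form a set of codimension
\[
6n+(6n-\ell+2)\geq8n+1>\dim\PP_Q.
\]
Hence, for general $g_{ij}$, the matrix has rank exactly $\ell-1$ at every point of $\PP_S$.

\smallskip\noindent\emph{Degrees on curves.}
Let $C$ be the normalization of an irreducible curve in $\PP_S$, and put $\alpha=A\cdot C$ and $\xi=\OO(1)\cdot C$. We claim that $\xi\geq\alpha$. If $\alpha=0$, then $C$ lies in a fibre of $\PP_S\to S$ and $\xi>0$. So assume that $\alpha>0$.

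In local trivializations, the jet of $g\zeta^r$ is $\zeta^{r-1}(g\zeta,\ \zeta\,\mathrm dg+rg\,\mathrm d\zeta)$. The jets of the sections $g_{ij}\zeta_i^r$ therefore equal $\zeta_i^{r-1}\mu_i$ for a regular section $\mu_i$ of $\mathcal J\otimes A^{1-r}$. Let $I$ be the set of indices for which $\zeta_i$ does not vanish identically on $C$. On $C$ we have $\sum_{i\in I}\zeta_i^{r-1}\mu_i=0$, so the $\mu_i$ define a map
\[
\mathcal Q=\operatorname{coker}\Bigl(A^{1-r}\xrightarrow{(\zeta_i^{r-1})}\OO_C^{I}\Bigr)\longrightarrow\mathcal J\otimes A^{1-r}.
\]
The $\zeta_i$ have no common zero, so $\mathcal Q$ is a vector bundle of rank $|I|-1\leq4n$ and degree $(r-1)\alpha=16n\alpha$. By the rank condition, the map is injective at a general point of $C$.

The target is filtered with graded pieces $A\otimes B_j$ and $A\otimes B_j\otimes\OO(1)$. Since $2A-B_j$ is nef, all of these have degree at most $3\alpha+\max(\xi,0)$ on $C$. Intersecting the filtration with $\mathcal Q$ gives
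\[
16n\alpha\leq4n\bigl(3\alpha+\max(\xi,0)\bigr).
\]
Thus $\xi\geq\alpha$, as claimed. It follows that $\Omega_S\otimes A^{-1}$ is nef. Since $A$ is ample, so is $\Omega_S$.
\end{proof}

\section{Local modifications}\label{sec:local}

We now change the class of a complete intersection of $d$ divisors by altering its ambient space, of dimension $n+d=4n+1$, over finitely many points.

\subsection{The effect of a modification}

A \emph{local model} is a smooth toric variety $V$ obtained from $\mathbb A=\mathbb A^{4n+1}$ by blowing up the origin, and then successively blowing up orbit closures that lie over the origin. A divisor on $V$ is \emph{exceptional} if it is supported over the origin. Since $\mathbb A\setminus\{0\}$ has trivial Picard group, every divisor on $V$ is linearly equivalent to an exceptional one. For exceptional divisors $D_j$, we define $[V;D_1,\dots,D_d]\in\Lambda$ using the corresponding blow-up of $\PP^{4n+1}$.

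A local model can be inserted at a point $p$ of any projective manifold $P$ of dimension $4n+1$. We choose \'etale coordinates at $p$ and perform the same blow-ups. The result is a projective manifold with the same fundamental group.

\begin{lemma}[Additivity]\label{lem:additive}
Let $\widetilde P$ be obtained from $P$ by inserting local models $V_p$ at finitely many distinct points $p$. For line bundles $L_j$ on $P$ and exceptional divisors $D_{j,p}$ on $V_p$, put $\widetilde L_j=L_j+\sum_pD_{j,p}$. Then
\[
[\widetilde P;\widetilde L_1,\dots,\widetilde L_d]=[P;L_1,\dots,L_d]+\sum_p[V_p;D_{1,p},\dots,D_{d,p}].
\]
\end{lemma}

\begin{proof}
The fibres over the points $p$ are disjoint, and each $L_j$ is trivial near each of them. Hence
\[
\prod_j\widetilde L_j=\prod_jL_j+\sum_p\prod_jD_{j,p}.
\]
Substitute this in~\eqref{eq:virtual}. The first product is represented by a cycle avoiding all of these fibres. Along that cycle, $T\widetilde P$ and $\widetilde L_j$ agree with $TP$ and $L_j$. The product indexed by $p$ is supported over $p$, where they agree with $TV_p$ and $D_{j,p}$. So the two sides have the same Chern numbers.
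\end{proof}

Call an exceptional divisor $E$ \emph{positive} if $\OO_V(E)$ is very ample relative to $\mathbb A$. The following definition is designed to match the hypotheses of Lemma~\ref{lem:ample}.

\begin{definition}
A \emph{modification} is a local model $V$ with exceptional divisors $E_0,\dots,E_d$ such that every $E_j$ and every $2E_0-E_j$ is positive. Its \emph{increment} is
\[
[V;rE_0+E_1,\dots,rE_0+E_d]\in\Lambda.
\]
\end{definition}

\begin{lemma}[Increments in every direction]\label{lem:generate}
There are finitely many modifications, depending only on $n$, whose increments $\theta_1,\dots,\theta_q$ generate the group $\Lambda$.
\end{lemma}

\begin{proof}
Let $\Lambda'$ be the subgroup generated by all increments. As $\Lambda$ is finitely generated, it suffices to prove that $\Lambda'=\Lambda$.

Fix a local model $V$ and a relatively ample exceptional divisor $E$. For large $t$, every tuple $(E_0,\dots,E_d)$ within a given distance of $(tE,\dots,tE)$ defines a modification. By~\eqref{eq:virtual}, the increment is polynomial in the tuple. Lemma~\ref{lem:span} lets us drop the positivity conditions. Taking $E_0=0$, we obtain
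\begin{equation}\label{eq:any}
[V;D_1,\dots,D_d]\in\Lambda'\qquad\text{for all exceptional divisors }D_1,\dots,D_d.
\end{equation}

Now let $\Pi=\prod_i\PP^{e_i}$, with $e_i\geq1$ and $n\leq\dim\Pi\leq2n$. We claim that $\Pi$ occurs as an orbit closure over the origin in some local model. The first blow-up gives the orbit closure $\PP^{4n}$. Suppose that $\Pi_0\times\PP^s$ occurs, where $\Pi_0$ is a product of projective spaces, and let $e<s$. Blow up $\Pi_0\times\PP^e$, where $\PP^e$ is a coordinate subspace. Its normal bundle in $\Pi_0\times\PP^s$ is $\OO_{\PP^e}(1)^{\oplus(s-e)}$. The strict transform of $\Pi_0\times\PP^s$ therefore meets the new exceptional divisor in the orbit closure
\[
\Pi_0\times\PP^e\times\PP^{s-e-1}.
\]
Since $\sum(e_i+1)\leq4n$, we can add all factors of $\Pi$ in this way. Taking a torus-fixed point in the remaining factor proves the claim.

The orbit closure $\Pi$ is a transversal intersection of $4n+1-\dim\Pi$ invariant prime divisors. One of these is exceptional, because the fibre over the origin is a divisor. Call it $D_1$, and replace the others by linearly equivalent exceptional divisors. This does not change their classes on the compact variety $D_1$.

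In~\eqref{eq:any} there remain $\dim\Pi-n$ divisors to choose. Every invariant prime divisor of $\Pi$ is cut out transversally by one of $V$, so the remaining divisors can have any prescribed classes on $\Pi$. By~\eqref{eq:virtual} and adjunction, $\Lambda'$ contains every $n$-dimensional virtual complete intersection in $\Pi$. Milnor's theorem now gives $\Lambda'=\Lambda$.
\end{proof}

\subsection{A supply of modifications}

Fix the modifications from Lemma~\ref{lem:generate}. If $E$ is positive, then the sections of $\OO_V(E)$ are regular functions on $\mathbb A\setminus\{0\}$. They thus form an ideal $\mathfrak a_E$ of the polynomial ring, which is trivial away from the origin. Choose $\nu\geq1$ such that $\mathfrak m_0^\nu\subset\mathfrak a_E$ for each of the finitely many divisors $E_j$ and $2E_0-E_j$ in our list. Put $u=2\nu+1$. These constants depend only on $n$.

Let $(X,H)$ be a base, and let $Z$ be a projective manifold of dimension $d$ with a very ample line bundle $h$. We work on $P=X\times Z$. By placing all modifications over one point of $X$, we keep the required multiple of $H$ bounded.

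\begin{lemma}[Many modifications]\label{lem:supply}
Let $w\geq3\nu$ and $0\leq N\leq(w/6\nu)^d/d!$ be integers. There is a set $\Sigma\subset P$ of $N$ points with the following property. Insert a local model at each $p\in\Sigma$, and choose on it a positive divisor $E_p$ with $\mathfrak m_0^\nu\subset\mathfrak a_{E_p}$. Then $uH+wh+\sum_pE_p$ generates $1$-jets on the resulting manifold $\widetilde P$.
\end{lemma}

\begin{proof}
Put $s=\lfloor w/3\nu\rfloor$, so that $s\geq w/6\nu$ and $\nu(s+1)<w$. Since $h$ has $d+1$ algebraically independent sections,
\[
\dim H^0(Z,(s-1)h)\geq\binom{s-1+d}{d}\geq\frac{s^d}{d!}\geq N.
\]
We can therefore choose a set $\Sigma_Z$ of $N$ points and sections $g_z$ of $(s-1)h$, for $z\in\Sigma_Z$, such that $g_z$ vanishes at every point of $\Sigma_Z$ except $z$.

For every $y\in Z$, some section of $sh$ vanishes on $\Sigma_Z\setminus\{y\}$ and not at $y$. This is clear if $y\in\Sigma_Z$. If $y\notin\Sigma_Z$ and some $g_z(y)\neq0$, multiply $g_z$ by a section of $h$ vanishing at $z$ and not at $y$. If all $g_z$ vanish at $y$, start with a section of $(s-1)h$ that is nonzero at $y$. Subtract a combination of the $g_z$ to make it vanish on $\Sigma_Z$, and multiply by a section of $h$ that is nonzero at $y$.

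The morphism defined by $H$ is finite and birational onto its image, so it separates some point $x_0$ from all other points of $X$. Put $\Sigma=\{x_0\}\times\Sigma_Z$. For every $y\in P$, there is then a section $\sigma_y$ of $H+sh$ that vanishes on $\Sigma\setminus\{y\}$ and not at $y$.

Let $\mathfrak a\subset\OO_P$ be the ideal that equals $\mathfrak a_{E_p}$ at each $p\in\Sigma$ and is trivial elsewhere. We claim that $\mathfrak a\otimes M$ is globally generated, where $M=\nu(H+sh)+\nu(H+h)$. At $y\notin\Sigma$, multiply $\sigma_y^\nu$ by a section that is nonzero at $y$. At $p\in\Sigma$, the sections of $\nu(H+h)$ surject onto $\OO_p/\mathfrak m_p^{\nu+1}$, since $H+h$ generates $1$-jets. As $\mathfrak m_p^{\nu+1}\subset\mathfrak m_p\mathfrak a_p$, those lying in $\mathfrak a_p$ generate it. Multiplying them by $\sigma_p^\nu$ proves the claim.

Because the $E_p$ are positive, the sections of $\mathfrak a\otimes M$ generate $M+\sum E_p$ and embed $\widetilde P$ in the product of $P$ with a projective space. Hence $M+\sum E_p+H+h$ generates $1$-jets. We obtain $uH+wh+\sum E_p$ by adding a nonnegative multiple of $h$.
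\end{proof}

\section{Coarse and precise corrections}\label{sec:corrections}

We keep $(X,H)$ and $(Z,h)$ fixed. The coarse correction is the choice of two degrees $w,w'$. Write $L_s=k(uH+sh)$ and
\[
\gamma(w,w')=[X\times Z;L_w,\dots,L_w,L_{w'}],
\]
with $d-1$ copies of $L_w$.

\begin{lemma}[Available classes]\label{lem:available}
There is a constant $\epsilon>0$, depending only on $n$, such that for all integers $w'\geq w\geq3\nu$ and $0\leq x_i\leq\epsilon w^d$, the class
\[
\gamma(w,w')+\sum_{i=1}^qx_i\theta_i
\]
contains a projective manifold with ample cotangent bundle and fundamental group $\pi_1(X)\times\pi_1(Z)$.
\end{lemma}

\begin{proof}
Take $\epsilon^{-1}=q\,d!\,(6\nu)^d$, and apply Lemma~\ref{lem:supply} with $N=\sum x_i$. Insert the $i$-th modification at $x_i$ of the points. On $\widetilde P$, put
\[
A=uH+wh+\sum_pE_{0,p},\qquad B_j=uH+wh+\sum_pE_{j,p}\quad(1\leq j\leq d).
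\]
By Lemma~\ref{lem:supply}, the bundles $A$, $B_j$ and $2A-B_j$ all generate $1$-jets. Choose a smooth member $Q$ of $|rA+B_d+k(w'-w)h|$. Apply Lemma~\ref{lem:ample} to $Q$ and the restrictions of $A,B_1,\dots,B_{d-1}$.

The resulting manifold $S$ has ample cotangent bundle, and Lemma~\ref{lem:additive} gives its class. It is obtained from $\widetilde P$ by passing successively to smooth ample divisors. Since $n\geq2$, the Lefschetz theorem shows that it is connected and has the stated fundamental group.
\end{proof}

By~\eqref{eq:virtual}, $\gamma$ is a polynomial of degree at most $d=\dim Z$. Terms containing a Chern class $c_j(Z)$ with $j>0$ have smaller degree. Thus its homogeneous part $\Gamma$ of degree $d$ has coordinates
\begin{equation}\label{eq:leading}
\Gamma_\psi(s,t)=\int_{X\times Z}\psi\Bigl(\frac{c(X)}{(1+L_s)^{d-1}(1+L_t)}\Bigr)L_s^{d-1}L_t.
\end{equation}
For comparable $w$ and $w'$, rounding the degrees costs $O(w^{d-1})$, while $\epsilon w^d$ modifications of each kind are available. This leaves room for an exact correction. Define
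\[
O(X,Z)=\Bigl\{\Gamma(s,t)+\sum_{i=1}^q\alpha_i\theta_i:\ 0<s<t,\quad 0<\alpha_i<\epsilon s^d\Bigr\}.
\]
This set is invariant under positive scaling, and it is open because the $\theta_i$ span $\Lambda_\RR$.

\begin{lemma}[Precise correction]\label{lem:precise}
The cone $O(X,Z)$ is $G$-filled for $G=\pi_1(X)\times\pi_1(Z)$.
\end{lemma}

\begin{proof}
By compactness, it suffices to treat a small neighbourhood of one point $v_0=\Gamma(s,t)+\sum\alpha_i\theta_i$ of the cone. The group $\Lambda$ is free and is generated by the $\theta_i$. Hence there are homomorphisms $\rho_i:\Lambda\to\ZZ$ with $v=\sum\rho_i(v)\theta_i$ for every $v\in\Lambda$.

Suppose that $v\in\Lambda$ satisfies $\lVert v-\lambda v_0\rVert\leq\eta\lambda$. Put
\[
w=\lfloor\lambda^{1/d}s\rfloor,\qquad w'=\lfloor\lambda^{1/d}t\rfloor,\qquad
v_1=v-\gamma(w,w')-\sum_i\lfloor\lambda\alpha_i\rfloor\theta_i.
\]
Then $v_1\in\Lambda$ and $\lVert v_1\rVert\leq\eta\lambda+O(\lambda^{1-1/d})$. The integers $x_i=\lfloor\lambda\alpha_i\rfloor+\rho_i(v_1)$ satisfy
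\[
v=\gamma(w,w')+\sum_ix_i\theta_i,\qquad \frac{x_i}{\lambda}=\alpha_i+O(\eta+\lambda^{-1/d}).
\]
Since $0<\alpha_i<\epsilon s^d$, we have $0\leq x_i\leq\epsilon w^d$ once $\eta$ is small and $\lambda$ is large. Lemma~\ref{lem:available} then realizes $v$.
\end{proof}

It remains to see which slopes occur in this cone.

\begin{lemma}[A path of slopes]\label{lem:path}
For every base, $a(\Gamma(1,t))>0$ for all $t>0$, and
\[
\lim_{t\to\infty}\frac{b(\Gamma(1,t))}{a(\Gamma(1,t))}=1.
\]
If $(Z,h)$ is fixed and the base runs through a sequence defining a robust vector $v$, then suitable positive multiples of the vectors $\Gamma(1,2)$ converge to $v$.
\end{lemma}

\begin{proof}
Since $H$ is ample and globally generated, $K_X+(n+1)H$ is globally generated, by Kodaira vanishing and Castelnuovo--Mumford regularity~\cite[\S1.8]{Laz04}. As $dku>n+1$, the class $K_X+(d-1)L_1+L_t$ is ample on $X\times Z$. Therefore
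\[
a(\Gamma(1,t))=\bigl(K_X+(d-1)L_1+L_t\bigr)^nL_1^{d-1}L_t>0.
\]
In~\eqref{eq:leading}, the terms of highest degree in $t$ in the canonical class and the second Chern class are $kth$ and $(kth)^2$. So $a(\Gamma(1,t))$ and $b(\Gamma(1,t))$ are polynomials in $t$ with the same leading term $(kt)^{n+1}h^{n+1}L_1^{d-1}$. Its coefficient is positive because $d\geq n+1$. This proves the limit.

Finally, expanding~\eqref{eq:leading} gives
\[
\Gamma(1,2)=\Bigl(\int_Zh^d\Bigr)\bigl(2k^d[X]+e(X,H)\bigr).
\]
Here each coordinate of $e(X,H)$ is a linear combination of the integrals in Definition~\ref{def:robust}, with coefficients depending only on $n$. Dividing by $2k^d\lambda_i\int_Zh^d$ proves the last assertion.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Every projective group is the fundamental group of a projective manifold $Z$ of dimension $d$. To see this, multiply by a projective space or take hyperplane sections.

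\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take $X=\PP^n$ with its hyperplane class, and $Z$ with fundamental group $G$. Lemma~\ref{lem:precise} gives a nonempty $G$-filled cone.

For the second assertion, take the union of the cones $O(X,\PP^d)$ over all bases. By compactness, a union of filled cones is filled. Its closure contains every vector $\Gamma(1,2)$, and hence every robust vector by Lemma~\ref{lem:path}. Lemma~\ref{lem:covers} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:group}]
The congruences are necessary by Lemma~\ref{lem:arithmetic}. For sufficiency in Theorem~\ref{thm:main}, put $\kappa=2+2/n$, take $Z=\PP^d$, and use the bases from Lemma~\ref{lem:covers}. For Theorem~\ref{thm:group}, put $\kappa=3$ if $n=2$ and $\kappa=2$ otherwise, take $Z$ with fundamental group $G$, and use the simply connected bases from Lemma~\ref{lem:simply}. In each case the bases define a robust vector with $b>0$ and slope $\kappa$. We may assume that $1+\delta\leq\kappa-\delta$.

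By Lemma~\ref{lem:path}, we can fix one of these bases and a number $t_1>2$ such that
\[
\frac ba<\frac1{\kappa-\delta}\quad\text{at }\Gamma(1,2),\qquad
\frac ba>\frac1{1+\delta}\quad\text{at }\Gamma(1,t_1).
\]
For a sufficiently small fixed $\eta\in(0,\epsilon)$, the path
\[
v(t)=\Gamma(1,t)+\eta\sum_{i=1}^q\theta_i,\qquad 2\leq t\leq t_1,
\]
has $a(v(t))>0$ throughout and satisfies the same inequalities at its endpoints. It lies in $O(X,Z)$. Fix a compact neighbourhood $\mathcal K$ of the path inside this cone.

Now let $(a_0,b_0)$ be a pair of positive integers satisfying~\eqref{eq:congruences}, with $1+\delta\leq a_0/b_0\leq\kappa-\delta$. By the intermediate value theorem, there are $t\in[2,t_1]$ and $\lambda>0$ such that $a(\lambda v(t))=a_0$ and $b(\lambda v(t))=b_0$. The form $a$ is bounded on the path, so $\lambda$ tends to infinity with $b_0$, uniformly over all such pairs.

Lemma~\ref{lem:arithmetic} gives a class $v'\in\Lambda$ with the same two numbers, within distance $C_n$ of $\lambda v(t)$. For large $b_0$, this class lies in $\lambda\mathcal K$. By Lemma~\ref{lem:precise}, it then contains a projective manifold $S$ with ample cotangent bundle and $\pi_1(S)\cong\pi_1(X)\times\pi_1(Z)$. Thus $a(S)=a_0$ and $b(S)=b_0$, and in the setting of Theorem~\ref{thm:group} we also have $\pi_1(S)\cong G$.
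\end{proof}

\end{document}
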